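\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\FP}{{\rm FP}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}

\title[Algebraic fibrations over the integers]{Hyperbolic manifolds that fiber algebraically \\ over the integers in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every arithmetic hyperbolic $n$-manifold of simplest type, closed or cusped, has a finite cover whose fundamental group maps onto $\Z$ with kernel of type $\FP_{\lfloor n/2\rfloor-1}$ over the integers. Every cohomology class is virtually a limit of such maps. In even dimensions the result applies to all arithmetic manifolds and is optimal.

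The proof rests on a $p$-adic version of Kielak's fibering theorem, and on the fact that totally geodesic hypersurfaces force the homology jump loci to have codimension at least two. Using the Leech lattice we also obtain a hyperbolic $25$-manifold where the kernel is finitely presented, and in fact of type ${\rm F}_{11}$.
\end{abstract}

\maketitle

\section*{Introduction}

Our main result is the following. All hyperbolic manifolds here are orientable and of finite volume. A \emph{virtual class} of a group $G$ is a homomorphism $\varphi\colon G'\to\R$ defined on a finite-index subgroup. We fix a word length on $G$ and set $\|\varphi\|=\sup|\varphi(g)|/|g|$.

\begin{teo}\label{main:teo}
Let $M$ be an arithmetic hyperbolic $n$-manifold of simplest type, closed or cusped, with $n\geq4$. There are a finite cover $M'$ and a homomorphism $\varphi\colon\pi_1(M')\to\Q$ with infinite cyclic image, whose kernel is of type $\FP_{\lfloor n/2\rfloor-1}(\Z)$.

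Given a virtual class $\varphi_0$ and $\varepsilon>0$, we may require that $\|\varphi-\varphi_0\|<\varepsilon$. When $n$ is odd, we may also require that the kernel be of type $\FP$ over every field.
\end{teo}

A group $K$ is \emph{of type} $\FP_m(k)$ if the trivial $kK$-module $k$ has a projective resolution that is finitely generated up to degree $m$. In even dimensions every arithmetic hyperbolic manifold is of simplest type, and we get a sharp statement.

\begin{cor}\label{even:cor}
Every arithmetic hyperbolic $2m$-manifold with $m\geq2$ virtually fibers algebraically with kernel of type $\FP_{m-1}(\Z)$ but not $\FP_m(\Q)$. In the closed case, the integral Novikov homology vanishes in all degrees other than $m$.
\end{cor}
\begin{proof}
A kernel of type $\FP_m(\Q)$ would force the middle $L^2$-Betti number to vanish \cite{F}, and this number is $|\chi|\neq0$. The last assertion follows from Poincar\'e duality and Section \ref{novikov:subsection}.
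\end{proof}

This is the Novikov homology that a perfect circle-valued Morse function would produce. The density in Theorem \ref{main:teo} also gives homotopical information. For $m\geq2$, a group is \emph{of type} ${\rm F}_m$ if and only if it is finitely presented and $\FP_m(\Z)$.

\begin{cor}\label{upgrade:cor}
Let $M$ be as in Theorem \ref{main:teo}. If $M$ virtually fibers algebraically with finitely presented kernel, then it does so with kernel of type ${\rm F}_{\lfloor n/2\rfloor-1}$.
\end{cor}

Italiano, Martelli, and Migliorini \cite{IMM} found finitely presented kernels in dimensions $7$ and $8$. We find one in dimension $25$, with a short argument that uses their polytope $P^7$ and needs no computer.

\begin{teo}\label{leech:teo}
There is a cusped hyperbolic $25$-manifold whose fundamental group maps onto $\Z$ with a kernel that is of type ${\rm F}_{11}$, and of type $\FP$ over every field.
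\end{teo}

We do not prove that any new manifold fibers over the circle. For a closed manifold of dimension $2m+1\geq7$, fibering amounts to having a finitely presented kernel of type $\FP_m(\Z)$, and Theorem \ref{main:teo} stops one degree earlier. We also leave finite presentability open in general.

\subsection*{Outline of the proof}
We need a class whose Novikov homology over $\Z$ vanishes up to degree $d=\lfloor n/2\rfloor-1$. Vanishing over every field is not enough. For instance, the polynomial $2+3t+2t^2$ is invertible in $k((t))$ for every field $k$, but not in $\Z((t))$. The trouble comes from its $2$-adic roots, which are not units.

We first show that there are no roots at all. On suitable covers, the characters with non-trivial homology in some degree $\leq d$ form a set of codimension at least two, so a generic line of characters misses it. To turn this commutative statement into one about Novikov homology, we build a division ring of convergent $p$-adic matrices that contains the group ring. We then combine three chain homotopies: a rational one, one modulo an integer, and a $p$-adic one.

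\subsection*{Related work}

\subsubsection*{Explicit examples}
Perfect circle-valued Morse functions were built in dimension $4$ by Battista and Martelli \cite{BM}, and in dimension $6$ by Italiano and Migliorini \cite{IM}. Cusped manifolds that fiber were built in dimension $5$ in \cite{IMM2}, and in dimension $7$ by Guo \cite{Gu}. Llosa Isenrich, Martelli, and Py \cite{LMP} obtained a kernel of type ${\rm F}_3$ in dimension $8$. For complex hyperbolic lattices, optimal results in all dimensions are due to Llosa Isenrich and Py \cite{LP}.

\subsubsection*{Field coefficients}
Following Agol \cite{A}, Kielak \cite{K} and Fisher \cite{F} characterised virtual algebraic fibering of RFRS groups over a field $k$ by the vanishing of $L^2$-Betti numbers over $k$. This gives the analogue of Theorem \ref{main:teo} over $\Q$. Chen \cite{C1} recently computed these numbers for hyperbolic manifolds over every field, and with \cite{FIK} he obtained a single kernel that works for all fields. He lists integral coefficients and finite presentability as the steps that remain \cite[Remark 1.4]{C1}.

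We use Chen's theorem, stated below as Theorem \ref{chen:teo}. It appears in a preprint, which in turn relies on a preprint of Goel on $L$-values. The finite presentability in Theorem \ref{leech:teo} does not depend on it.

\subsubsection*{Methods}
Section \ref{ring:section} extends Kielak's theorem from fields to valued fields. The use of an order on the group is inspired by the proof of that theorem given by Okun and Schreve \cite{OS}, and monotone operators come from the work of Dubrovin and Gr\"ater \cite{Gr}. The role of $p$-adic valuations in integral finiteness properties goes back to Bieri and Groves \cite{BG}. Chen \cite{C2} used totally geodesic hypersurfaces to show that twisted $L^2$-Betti numbers of congruence manifolds vanish. Our Proposition \ref{jump:prop} is a result of the same kind for non-congruence covers.

\subsection*{Structure of the paper}
We build the division rings in Section \ref{ring:section}. We prove Theorem \ref{main:teo} and Corollary \ref{upgrade:cor} in Section \ref{fibrations:section}, and Theorem \ref{leech:teo} in Section \ref{leech:section}.

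\section{The division rings}\label{ring:section}

In this section $G$ is a finitely generated group with a left-invariant word metric ${\rm dist}$, and $C$ is a bounded complex of finitely generated free left $\Z G$-modules.

\subsection{Novikov homology}\label{novikov:subsection}
A \emph{height} for a virtual class $\varphi\colon G'\to\R$ is a function $u\colon G\to\R$ with $u(\gamma g)=\varphi(\gamma)+u(g)$ for all $\gamma\in G'$. Let $k$ be a commutative ring. A \emph{Novikov sum} is a formal sum $\sum_{g\in G}a_gg$ with $a_g\in k$ that has, for every $t$, only finitely many terms with $u(g)\leq t$. Replacing each copy of $\Z G$ in $C$ by the Novikov sums gives the usual Novikov complex of $(G',\varphi)$. We say that $\varphi$ is \emph{$k$-acyclic up to degree $d$} if its homology vanishes in degrees $\leq d$.

Suppose that $C$ comes from a finite classifying space for $G$ and that $\varphi\neq0$ is rational. Then $\ker\varphi$ is of type $\FP_d(k)$ if and only if both $\varphi$ and $-\varphi$ are $k$-acyclic up to degree $d$. This is the criterion of Bieri -- Renz and Sikorav, see \cite{BR,B,F}.

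By a \emph{matrix} we mean a function $x\colon G\times G\to k$. It is \emph{$G'$-invariant} if $x(\gamma g,\gamma h)=x(g,h)$ for all $\gamma\in G'$. We view an element of $kG$ as the matrix whose $(g,h)$ entry is the coefficient of $g^{-1}h$. A \emph{Novikov matrix} is a $G'$-invariant matrix whose rows are Novikov sums. These matrices form a ring that acts on the right on Novikov sums. We set
$$v(x)=\min\{u(h)-u(g)\ |\ x(g,h)\neq0\},$$
so that $v(xy)\geq v(x)+v(y)$. An \emph{operator} between the modules of $C$ is a finite array of matrices, and we use the same terms for operators.

The class $\varphi$ is $k$-acyclic up to degree $d$ if and only if there are $G'$-invariant operators $H,E$ with finitely supported rows such that
\begin{equation}\label{certificate:eqn}
\partial H+H\partial=1-E,\qquad v(E)>0
\end{equation}
in degrees $\leq d$. In one direction we truncate a contraction. In the other, $(1-E)^{-1}H$ is a contraction, and its valuation $v$ is at least $v(H)$.

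An \emph{open family} is a set of virtual classes that is closed under restriction and meets each $H^1(G';\R)$ in an open set. The classes that admit a height for which a given identity (\ref{certificate:eqn}) has $v(E)>0$ form an open family.

\subsection{Towers}
A \emph{tower} consists of finite-index normal subgroups $G=G_0>G_1>\cdots$ and surjections $\psi_l\colon G_l\to\Z^{d_l}$, whose kernels $K_l$ are normal in $G$ and satisfy
$$K_{l+1}<K_l<G_{l+1},\qquad\bigcap_lK_l=\{1\}.$$
The \emph{opposite} tower is given by the maps $-\psi_l$.

The group $G/K_l$ is poly-$\Z$. For a field $k$, the ring $k[G/K_l]$ therefore has a division ring of fractions $D_l$. We have $D_l=k(\Z^{d_l})\otimes_{kG_l}kG$, where $k(\Z^{d_l})$ is a field of rational functions. By a theorem of Jaikin-Zapirain \cite[Theorem 1.2 and Corollary 1.3]{J}, the rank over $D_l$ of a finite array of elements of $kG$ equals, for large $l$, its rank over the Hughes-free division ring of $kG$. So for every subgroup $H<G$ with a finite classifying space we have
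\begin{equation}\label{approx:eqn}
\dim_{D_l}H_q(H;D_l)=b_q^{(2)}(H;k)\quad\text{for all large }l.
\end{equation}
In characteristic zero the right-hand side is the usual $L^2$-Betti number.

Choose functions $u_l\colon G\to\Z^{d_l}$ with $u_l(\gamma g)=\psi_l(\gamma)+u_l(g)$ for $\gamma\in G_l$. They are Lipschitz. We order integer vectors lexicographically, and we order $G$ by comparing the sequences $(u_0(g),u_1(g),\ldots)$. If $l$ is the first index with $hg^{-1}\notin K_l$, then $g<h$ precisely when $\psi_l(hg^{-1})>0$. So this is a total order, invariant under \emph{right} multiplication. In the same way $u_0,\ldots,u_l$ order $G/K_l$.

\subsection{Tame matrices}
Let $k$ be either $\Q_p$ with its valuation $\nu$, or one of $\Q,\F_p$ with the trivial valuation $\nu=0$. The \emph{symbol of level $j$} of a non-zero entry $x(g,h)$ is the integer vector
$$\big(\nu(x(g,h)),\ u_0(h)-u_0(g),\ \ldots,\ u_j(h)-u_j(g)\big).$$
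A matrix $x$ is \emph{tame of level $j$} if it is $G_j$-invariant, and there are a constant $c$, a finite set $B$ of vectors, and a finite set $V$ of positive vectors, such that the symbol of every non-zero entry $x(g,h)$ can be written as
\begin{equation}\label{tame:eqn}
b+v_1+\cdots+v_r\quad\text{with}\quad b\in B,\quad v_i\in V,\quad{\rm dist}(g,h)\leq c(r+1).
\end{equation}
It is \emph{small} if we can take $B=\{0\}$ and $r\geq1$. We always include $(1,0,\ldots,0)$ in $V$, so that (\ref{tame:eqn}) persists when the valuation of an entry increases.

A tame matrix of level $j$ is also tame of level $j+1$. Indeed $u_{j+1}(h)-u_{j+1}(g)$ has size $O(r+1)$, so it can be split into bounded parts and appended to $b,v_1,\ldots,v_r$. This does not affect the positivity of the $v_i$.

The valuations of the entries of a tame matrix are bounded below. Moreover some linear form is positive on the finite set $V$, and hence
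\begin{equation}\label{bounded:eqn}
r\text{ and }{\rm dist}(g,h)\text{ are bounded in terms of the symbol.}
\end{equation}

\begin{lemma}\label{ring:lemma}
The tame matrices form a ring that contains $kG$. If $y$ is small, then $1+y$ is invertible in this ring.
\end{lemma}
\begin{proof}
Symbols add when entries are multiplied. Fix $g$ and $h'$. By (\ref{bounded:eqn}), only finitely many terms of $\sum_hx(g,h)y(h,h')$ have valuation below a given bound, so the sum converges. The valuation of a sum is at least that of one of its terms. Therefore sums and products of tame matrices are tame. The same estimate justifies associativity.

If $y$ is small, the terms that contribute to $y^i$ satisfy (\ref{tame:eqn}) with $b=0$, $r\geq i$, and distance at most $2cr$. So $\sum_i(-y)^i$ converges entrywise to a tame matrix.
\end{proof}

\subsection{Leading entries}
The \emph{leading entry} of a non-zero row $g$ is the one for which the pair $(\nu(x(g,h)),h)$ is lexicographically smallest. We denote its column by $\pi_x(g)$.

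\begin{lemma}\label{leading:lemma}
Let $x$ be tame. At some level, every non-zero row has a unique entry of smallest symbol, which is then its leading entry. If all the rows are non-zero and $\pi_x$ is injective, then $x$ has a tame inverse.
\end{lemma}
\begin{proof}
Let $x$ have level $j$ and fix a non-zero row. The expression (\ref{tame:eqn}) assigns an element of $B\times\mathbb N^V$ to each non-zero entry. By Dickson's lemma, every subset of $\mathbb N^V$ has finitely many minimal elements. So there are finitely many \emph{basic} entries, such that the expression for any other entry is obtained from a basic one by adding vectors of $V$.

In particular there is a smallest symbol in the row. By (\ref{bounded:eqn}) it is attained in finitely many columns, and these are distinct modulo $K_{j'}$ for large $j'$. There are finitely many $G_j$-orbits of rows and $K_{j'}$ is normal, so one $j'$ works for all rows. This proves the first assertion, at level $j'$.

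The map $\pi_x$ is $G_{j'}$-equivariant and $G_{j'}$ has finite index. So if $\pi_x$ is injective, it is bijective. The leading entries then form a monomial matrix $\mu$, and both $\mu$ and $\mu^{-1}$ are tame. Write $x=\mu(1+y)$. The symbols of $y$ are the differences between the symbols of the non-leading entries and that of the leading entry in the same row.

Choose basic entries again, now at level $j'$, in representatives of the finitely many orbits of rows. Add to $V$ the positive differences given by the basic entries. Every symbol of $y$ is then a non-empty sum of vectors of $V$, and the number of summands differs from the original $r$ by a bounded amount. So $y$ is small and Lemma \ref{ring:lemma} applies.
\end{proof}

Everything said so far applies also to $G/K_l$, with symbols of level $l$. Call a tame matrix $x$ on $G/K_l$ \emph{monotone} if all its rows are non-zero, all its leading entries have the same valuation, and $\pi_x$ is strictly increasing.

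\begin{lemma}\label{monotone:lemma}
The division ring $D_l$ embeds in the ring of tame matrices on $G/K_l$, and its non-zero elements are monotone.
\end{lemma}
\begin{proof}
Let $x\neq0$ lie in $k[G/K_l]$, and let $S$ be the set of group elements whose coefficients have smallest valuation. Then $\pi_x(g)=\min gS$. This is strictly increasing because the order is right-invariant. So $x$ is monotone, and it is invertible by Lemma \ref{leading:lemma}. This gives the embedding.

If $x$ is monotone and $z$ is tame with non-zero row $g$, then the leading entry of row $g$ of $zx$ lies in column $\pi_x(\pi_z(g))$, and valuations add. It follows that products and inverses of monotone matrices are monotone.
\end{proof}

\subsection{The division ring}
Let $x$ be a tame matrix on $G$ of level at most $l$. We define a matrix $x_l$ on $G/K_l$ by
$$x_l(gK_l,hK_l)=\sum_{h'\in hK_l}x(g,h').$$
The sum converges by (\ref{bounded:eqn}), the matrix $x_l$ is tame, and $x\mapsto x_l$ respects sums and products. Let $\cD$ be the ring of the tame matrices $x$ such that $x_l\in D_l$ for all large $l$. It contains $kG$.

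\begin{teo}\label{division:teo}
The ring $\cD$ is a division ring.
\end{teo}
\begin{proof}
Let $x\in\cD$ be non-zero, and let $l$ be large. By Lemma \ref{leading:lemma}, each non-zero row of $x$ has a unique entry of smallest symbol of level $l$. This entry cannot be cancelled in $x_l$, and it determines the leading entry of the corresponding row of $x_l$.

So $x_l\neq0$, and $x_l$ is monotone by Lemma \ref{monotone:lemma}. Hence all the rows of $x$ are non-zero, and $\pi_x$ induces an injective map on $G/K_l$. This holds for all large $l$ and $\bigcap K_l=\{1\}$, so $\pi_x$ is injective. By Lemma \ref{leading:lemma} there is a tame inverse $x^{-1}$. Finally $(x^{-1})_l=x_l^{-1}$ lies in $D_l$ for large $l$.
\end{proof}

Given $\chi\colon G\to\Z$ and a central variable $t$, we let $g\in G$ act on $\cD[t^{\pm1}]$ and on $D_l[t^{\pm1}]$ as $gt^{\chi(g)}$.

\begin{cor}\label{lift:cor}
If $H_q(D_l\otimes C)=0$ for all large $l$, then $H_q(\cD\otimes C)=0$. If $H_q(D_l[t^{\pm1}]\otimes C)=0$ for all large $l$, then $H_q(\cD[t^{\pm1}]\otimes C)=0$.
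\end{cor}
\begin{proof}
Let $R$ be $\cD$ or $\cD[t^{\pm1}]$. This ring is Euclidean on both sides. After a change of bases, $R\otimes C$ is therefore a sum of complexes of the form $R$ and $R\xrightarrow{f}R$ with $f\neq0$. The decomposition involves finitely many elements of $\cD$, so it specialises for large $l$. Non-zero coefficients are invertible and hence stay non-zero. In particular $f$ is a unit if and only if its specialisation is.
\end{proof}

\subsection{From tame matrices to Novikov matrices}

\begin{prop}\label{eta:prop}
Consider finitely many tame matrices, for a tower or for its opposite, over any of the fields $\Q,\F_p,\Q_p$. There are an index $j$ and a class $\eta\colon G_j\to\Q$ with the following properties, where $\eta$ is replaced by $-\eta$ for the opposite tower.
\begin{enumerate}
\item The matrices over $\Q$ and $\F_p$ are Novikov matrices for $\eta$.
\item If a multiple of one of the matrices over $\Q_p$ has entries in $\Z_p$, its reduction modulo any power of $p$ is a Novikov matrix for $\eta$.
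\end{enumerate}
The class $\eta$ is a linear combination of the coordinates of $\psi_0,\ldots,\psi_j$. If $d_0>0$, it can be taken arbitrarily close in $H^1(G_j;\R)$ to the first coordinate of $\psi_0$.
\end{prop}
\begin{proof}
Let $j$ be a common level. Let $\lambda$ be the linear form on $\Z^{d_0}\oplus\cdots\oplus\Z^{d_j}$ with coefficients $1,\varepsilon,\varepsilon^2,\ldots$, where $\varepsilon>0$ is rational. For small $\varepsilon$ we have $\lambda(w)>0$ whenever $(0,w)$ lies in one of the sets $V$. Set $\eta=\lambda(\psi_0,\ldots,\psi_j)$, with height $u=\lambda(u_0,\ldots,u_j)$.

Consider the entries with valuation below a given bound. In (\ref{tame:eqn}), only boundedly many $v_i$ have non-zero first coordinate. Hence $u(h)-u(g)$ grows at least linearly in $r$, and therefore in ${\rm dist}(g,h)$.
\end{proof}

With the trivial valuations we recover the theorem of Kielak \cite{K,J,F}, in the form that we need.

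\begin{cor}\label{kielak:cor}
Consider finitely many triples $(C,k,d)$, where $k$ is $\Q$ or $\F_p$, such that $H_q(D_l\otimes C)=0$ for $q\leq d$ and all large $l$. There is a class $\eta$, as in Proposition \ref{eta:prop}, such that $\pm\eta$ are $k$-acyclic up to degree $d$ for each triple.
\end{cor}
\begin{proof}
By Corollary \ref{lift:cor} there are contractions over $\cD$ in degrees $\leq d$, both for the tower and for its opposite. Apply Proposition \ref{eta:prop} to their entries.
\end{proof}

\section{The algebraic fibrations}\label{fibrations:section}

We now let $M=\Hy^n/G$ be a hyperbolic manifold with $n\geq4$, and we set $d=\lfloor n/2\rfloor-1$. The complex $C$ comes from a finite classifying space for $G$.

\subsection{Walls}
A \emph{wall system} on $M$ is a finite family of connected, embedded, two-sided, totally geodesic hypersurfaces of finite volume, called \emph{walls}. Distinct walls may cross. The system is \emph{special} if the following hold.
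\begin{itemize}
\item[(W1)] No non-trivial element of $G$ preserves a component of the complement of the lifts of the walls in $\Hy^n$.
\item[(W2)] Any two distinct lifts of a wall $S$ are separated by a lift of a wall that is either equal to $S$ or disjoint from $S$.
\end{itemize}
On a finite cover, the components of the preimages of the walls form again a special system. The next result is the virtual specialness theorem of Bergeron, Haglund, and Wise \cite{BHW}. We include a proof of the version that we use.

\begin{prop}\label{walls:prop}
Every arithmetic hyperbolic manifold of simplest type has a finite cover with a special wall system.
\end{prop}
\begin{proof}
We may suppose that $G$ has finite index in ${\rm O}(f,\mathcal O)$, for an admissible form $f$ over the ring of integers $\mathcal O$ of a totally real field. The hyperplanes $e^\perp$ with $e\in\mathcal O^{n+1}$ are dense among all hyperplanes, and each projects to a properly immersed hypersurface of finite volume.

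Remove from $\Hy^n$ an invariant family of disjoint open horoballs centred at the cusps, and call $Y$ the remaining cocompact set. By compactness, there is a finite union $\cH$ of orbits of hyperplanes $e^\perp$ with this property: for every segment of length $4$ with midpoint in $Y$, some member of $\cH$ separates the two hyperplanes orthogonal to the segment at its ends. For each cusp we add finitely many orbits that cut its horospheres into bounded cells. Every loxodromic axis now crosses a member of $\cH$, and so does every parabolic orbit. This gives (W1).

We claim that for some $R$, two members of $\cH$ at distance more than $R$ are separated by a third. This is clear if their common perpendicular meets $Y$ at distance at least $2$ from both ends. Otherwise the middle part of the perpendicular lies in one horoball, whose centre we put at infinity in the half-space model. The non-vertical members of $\cH$ have bounded radius, and the ends of the perpendicular have height bounded below. For large $R$ the two hyperplanes are therefore far apart in the Euclidean metric, and a vertical member of $\cH$ separates them.

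Choose an invariant set of integral normal vectors for $\cH$, consisting of finitely many orbits. The products $\langle e,e'\rangle$ for hyperplanes at distance at most $R$ form a finite set, because they are algebraic integers with bounded conjugates. Choose $N$ so that these products are distinct modulo $N$. There are also finitely many orbits of pairs of hyperplanes that are parallel at a cusp and not separated by a third. We require that their normals be distinct modulo $N$.

Let $\gamma\in G$ be congruent to the identity modulo $N$. If both $e'^\perp$ and $\gamma e'^\perp$ are within distance $R$ of $e^\perp$, then $\langle e,\gamma e'\rangle=\langle e,e'\rangle$. Taking $e'=e$, we find that a translate $\gamma e^\perp$ within distance $R$ of $e^\perp$ either has $\gamma e=e$ or is parallel to $e^\perp$ at a cusp. So in the congruence cover the walls are embedded and two-sided, and two distinct lifts $H,H'$ of a wall are always separated by a member of $\cH$.

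Among the separating hyperplanes pick one, $H''$, that is not itself separated from $H$. It lies within distance $R$ of $H$. By the equality of products, no translate $\gamma H''$ crosses $H$. This gives (W2).
\end{proof}

\subsection{Two towers}
Let $M$ have a special wall system, and write $M_l=\Hy^n/G_l$. We define two towers inductively, setting $G_{l+1}=\psi_l^{-1}(2\Z^{d_l})$ in both cases. In the \emph{wall tower}, $\psi_l$ records the algebraic intersection numbers with the walls of $M_l$, and $\Z^{d_l}$ is its image. In the \emph{full tower}, $\psi_l$ is the map onto the free part of $H_1(M_l;\Z)$.

\begin{lemma}\label{tower:lemma}
Both are towers, and $\bigcap G_l=\{1\}$. In particular $G$ is RFRS.
\end{lemma}
\begin{proof}
Only the triviality of the intersection needs a proof. Note that the elements of $G_{l+1}$ meet every wall of $M_l$ an even number of times.

Let $g\neq1$ and let $x\in\Hy^n$ be generic. By (W1) the segment $[x,gx]$ crosses a non-empty finite set of lifts of walls. Suppose that two of them lie in the same $G_l$-orbit, and choose such a pair $H,H'$ whose crossing points are closest. Let $H''$ separate them as in (W2), applied to $M_l$. By minimality, the subsegment from $H$ to $H'$ crosses no other lift of the wall of $H''$. So this wall is different from the wall of $H$, and hence disjoint from it.

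An element of $G_l$ that sends $H$ to $H'$ is represented by this subsegment followed by a path in $H'$. It meets the wall of $H''$ exactly once, so it is not in $G_{l+1}$. Thus $H$ and $H'$ lie in different $G_{l+1}$-orbits.

For large $l$ the crossed hyperplanes therefore lie in distinct $G_l$-orbits. If $g\in G_l$, it then meets some wall of $M_l$ exactly once, and $g\notin G_{l+1}$.
\end{proof}

We can now apply the following result. In characteristic zero it is classical and holds for all hyperbolic manifolds.

\begin{teo}[Chen {\cite[Theorem 1.1]{C1}}]\label{chen:teo}
If a finite-volume hyperbolic $n$-manifold $M$ has virtually RFRS fundamental group, then $b_q^{(2)}(M;k)=0$ for every field $k$ and every $q\neq n/2$.
\end{teo}

Apply Corollary \ref{kielak:cor} to the wall tower with $k=\Q$, using (\ref{approx:eqn}). After replacing $M$ with a finite cover, with walls $S_1,\ldots,S_r$ and dual classes $h_1,\ldots,h_r$, we get:
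\begin{itemize}
\item[(W3)] Some integral combination $\omega=\sum n_ih_i$ is $\Q$-acyclic up to degree $d$.
\end{itemize}
This property also passes to finite covers. From now on $M$ satisfies (W1), (W2), and (W3), and we only use full towers.

\subsection{The jump loci}
A character $z\in T_l={\rm Hom}(\Z^{d_l},\C^*)$ defines a local system on $M_l$. Let $Z_l\subset T_l$ be the set of the $z$ such that $H_q(M_l;z)\neq0$ for some $q\leq d$. It is an algebraic subset defined over $\Q$.

\begin{prop}\label{jump:prop}
For all large $l$, the set $Z_l$ has codimension at least two.
\end{prop}
\begin{proof}
The walls are hyperbolic $(n-1)$-manifolds and $d<(n-1)/2$. So the $L^2$-Betti numbers of $M$ and of every $S_i$ vanish up to degree $d$. Let $\widetilde S_i$ be the full preimage of $S_i$ in $M_l$. By (\ref{approx:eqn}) and Shapiro's lemma, for large $l$ and generic $z$ we have
$$H_q(M_l;z)=0,\qquad H_q(\widetilde S_i;z)=0\qquad\text{for all }q\leq d\text{ and all }i.$$
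For $s\in\C^*$, the character $s^{h_i}$ is trivial on $\widetilde S_i$ and on its complement. For generic $z$, for $q\leq d$, and for \emph{every} $s$, the Mayer -- Vietoris sequence gives
$$H_q(M_l;zs^{h_i})\cong H_q(M_l\setminus\widetilde S_i;z)\cong H_q(M_l;z)=0.$$

Suppose that $Z_l$ has an irreducible component $Z$ of codimension one. We have just seen that the irreducible set $\{zs^{h_i}\ |\ z\in Z,\ s\in\C^*\}$ is not dense. It contains $Z$, so it equals $Z$. Thus $Z$ is invariant under every $s^{h_i}$, and hence under $s^\omega$.

Pick $z\in Z$. The map $g\mapsto z(g)s^{\omega(g)}$ extends to a homomorphism from the rational Novikov ring of $(G_l,\omega)$ to the field $\C((s))$. By (W3), the homology of $M_l$ with coefficients in $zs^\omega$ vanishes up to degree $d$ for all but finitely many $s$. This contradicts the invariance of $Z$.
\end{proof}

\begin{cor}\label{twisted:cor}
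Let $k=\Q_p$. For every $\chi\colon G\to\Z$ and every $q\leq d$ we have $H_q(\cD[t^{\pm1}]\otimes C)=0$.
\end{cor}
\begin{proof}
Let $l$ be large. By Proposition \ref{jump:prop}, the set $\{zt^\chi\ |\ z\in Z_l,\ t\in\C^*\}$ lies in a proper subvariety of $T_l$ defined over $\Q$. Pick $z\in T_l$ with algebraically independent coordinates. Then $zt^\chi\notin Z_l$ for every $t\in\C^*$, and hence the homology of $M_l$ with coefficients in $\C[t^{\pm1}]$, twisted by $zt^\chi$, vanishes up to degree $d$.

The point $z$ embeds $\Q(\Z^{d_l})$ in $\C$, and vanishing is unaffected by field extensions. So the same holds with coefficients in $\Q_p(\Z^{d_l})[t^{\pm1}]$. By Shapiro's lemma $H_q(D_l[t^{\pm1}]\otimes C)=0$, and we conclude by Corollary \ref{lift:cor}.
\end{proof}

\subsection{Integral coefficients}

\begin{teo}\label{open:teo}
Let $M$ be a hyperbolic $n$-manifold that virtually has a special wall system. Every non-empty open family $\cU$ contains a rational class $\varphi$ such that $\pm\varphi$ are $\Z$-acyclic up to degree $d$. If $n$ is odd, we may require that they be also acyclic in all degrees over every field.
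\end{teo}
\begin{proof}
Set $e=d$ if $n$ is even, and $e=n$ if $n$ is odd. We pass to a finite cover at the start of each step, and we keep calling it $M=\Hy^n/G$.

\emph{Step 1: the rationals.} We may suppose that $M$ satisfies (W1), (W2), (W3), and that $\cU$ contains a non-zero rational class of $G$. Choose the full tower so that the first coordinate of $\psi_0$ is a positive multiple of this class. By Corollary \ref{kielak:cor} and Theorem \ref{chen:teo}, the family $\cU$ contains a class that is $\Q$-acyclic up to degree $e$, and so is its opposite.

Clearing denominators in (\ref{certificate:eqn}), we get an integer $m\geq2$ and, for each sign, an identity over $\Z$
\begin{equation}\label{Q:eqn}
\partial H+H\partial=m-E,\qquad v(E)>0,
\end{equation}
where $H$ and $E$ have finitely supported rows. We shrink $\cU$ to the open family where these two identities have $v(E)>0$ for a suitable height. All its members and their opposites are acyclic up to degree $e$ over every field in which $m\neq0$.

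\emph{Step 2: the primes that divide $m$.} We apply Corollary \ref{kielak:cor} in the same way to the fields $\F_p$ with $p\,|\,m$. We get a rational class $\chi\in\cU$ such that $\pm\chi$ are acyclic up to degree $e$ over these fields too. We shrink $\cU$ so that this holds for all its members. After rescaling $\chi$ and $\cU$, and passing to a cover, we have $\chi\colon G\to\Z$. We fix a height $u_\chi$ for $\chi$ for which (\ref{Q:eqn}) holds, by assigning a suitable constant to each basis element of $C$.

\emph{Step 3: a $p$-adic contraction of bounded width.} All the identities below hold in degrees $\leq d$. Let $p\,|\,m$ and $k=\Q_p$. By Corollary \ref{twisted:cor} there is a contraction $\sum_{|i|\leq c}X_it^i$ of $\cD[t^{\pm1}]\otimes C$. Define
$$Y(g,h)=X_{\chi(h)-\chi(g)}(g,h).$$
The $(g,h)$ entry of the twisted differential is homogeneous of degree $\chi(h)-\chi(g)$ in $t$. Taking the terms of this degree in the equation of the contraction, we find $\partial Y+Y\partial=1$. The operator $Y$ is tame, and it is supported where $|\chi(h)-\chi(g)|\leq c$.

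We do this for every $p\,|\,m$, for the tower and for its opposite. Choose $a$ so that all the operators $m^aY$ have $p$-adically integral entries. Let $\eta$ be the class given by Proposition \ref{eta:prop}, with height $u_\eta$. We show that
$$\varphi=\chi+\delta\eta$$
is $\Z$-acyclic up to degree $d$ for all small $\delta>0$. The same argument applies to $-\varphi$, and $\varphi\in\cU$ for small $\delta$, so this will conclude the proof. We measure $v$ with the height $u_\chi+\delta u_\eta$.

\emph{Step 4: three homotopies.} First, there is an $\alpha>0$ such that $v(E)\geq\alpha$ in (\ref{Q:eqn}) for all small $\delta$.

Second, $\chi$ is $\Z/m^a$-acyclic up to degree $d$, because $\Z/m^a$ is an iterated extension of fields $\F_p$ with $p\,|\,m$. By (\ref{certificate:eqn}), for all small $\delta$ there is a Novikov contraction modulo $m^a$ whose valuation is bounded below independently of $\delta$. We lift it to $\Z$ with the same support, and we get
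\begin{equation}\label{mod:eqn}
\partial H'+H'\partial=1-m^aE',\qquad v(E')\geq-\beta,
\end{equation}
where $\beta$ does not depend on $\delta$.

Third, let $b\geq a$. By the Chinese remainder theorem, the reductions of the operators $m^aY$ assemble to one operator modulo $m^b$. We lift it to an integral operator $Y_b$ with the same support, and we get
\begin{equation}\label{padic:eqn}
\partial Y_b+Y_b\partial=m^a-m^bE_b.
\end{equation}
Both $Y_b$ and $E_b$ are Novikov operators for $\eta$. On their supports $u_\chi$ varies by at most a constant $c'$ that does \emph{not} depend on $b$. So they are Novikov operators for $\varphi$, and $v(E_b)\geq-c'-\delta L_b$ for some constant $L_b$.

We now fix $b$ with $b\alpha>\beta+c'+1$, and then take $\delta$ so small that $\delta L_b\leq1$. The operator $\Theta=E'E_bE^b$ has $v(\Theta)>0$.

Let $z$ be a Novikov cycle of degree $\leq d$. The Novikov complex has no $\Z$-torsion. So (\ref{mod:eqn}) shows that $zE'$ is a cycle, and then (\ref{padic:eqn}) shows that $zE'E_b$ is a cycle. Using (\ref{mod:eqn}), (\ref{padic:eqn}), and $b$ times (\ref{Q:eqn}), we find the homologies
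$$z\ \sim\ m^azE'\ \sim\ m^bzE'E_b\ \sim\ z\Theta.$$
More precisely, $z-z\Theta=zL\partial$ for a Novikov operator $L$ that does not depend on $z$. The series $\sum_{i\geq0}z\Theta^iL$ converges and its boundary is $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:teo}]
By Proposition \ref{walls:prop} we may apply Theorem \ref{open:teo} to the open family $\{\|\varphi-\varphi_0\|<\varepsilon\}$. The resulting class is non-zero, since it is acyclic in degree $0$. The finiteness properties of its kernel follow from Section \ref{novikov:subsection}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{upgrade:cor}]
A non-zero rational class $\varphi$ has finitely presented kernel if and only if $\pm\varphi$ lie in the homotopical invariant $\Sigma^2$. This invariant is open and passes to finite-index subgroups \cite{R,BR}. So the classes with $\pm\varphi\in\Sigma^2$ form a non-empty open family, and Theorem \ref{open:teo} applies.
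\end{proof}

\section{Dimension 25}\label{leech:section}

\subsection{Conway's polytope}
Let $\Lambda\subset\R^{24}$ be the Leech lattice, with minimal norm $4$. Let $W$ be the Coxeter group with one generator $s_v$ for each $v\in\Lambda$, where $s_us_v$ has order $2$ if $|u-v|^2=4$, order $3$ if $|u-v|^2=6$, and infinite order if $|u-v|^2\geq8$.

Conway \cite{Co} proved that $W$ is the reflection group of the even unimodular lattice ${\rm II}_{25,1}$, and that
$$\Gamma=W\rtimes\Lambda$$
has finite index in its automorphism group. Here $\Lambda$ permutes the generators by translation. So $\Gamma$ is an arithmetic lattice of simplest type acting on $\Hy^{25}$. Any $26$ generators of $W$ generate an infinite group, since a finite reflection group of $\Hy^{25}$ has rank at most $25$.

We will find a virtual class $\varphi$ of $\Gamma$ with $\pm\varphi\in\Sigma^2$. Theorem \ref{leech:teo} then follows from Theorem \ref{open:teo}, as in the proof of Corollary \ref{upgrade:cor}. The facts about $\Lambda$ that we use are in \cite[Chapters 4, 10, and 14]{CS}.

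\subsection{The upper links}
We use the standard coordinates, scaled by $\sqrt8$, and we set $a_0=(4,4,0^{22})$. Choose a homomorphism $\psi\colon\Lambda\to\Z$ that is non-zero on all the vectors of norm $4$ and $6$, and positive on the minimal vectors $a$ with $a\cdot a_0>0$. Let $A$ be the set of minimal vectors with $\psi>0$.

For $v\in\Lambda$, let $E_v<W$ be generated by the $s_{v+a}$ with $a\in A$. It commutes with $s_v$. Suppose that $|u-v|^2\in\{4,6\}$ and $\psi(u)>\psi(v)$. We let $E_{v,u}<E_v$ be generated by those $s_{v+a}$ for which also $|v+a-u|^2=4$. It commutes with both $s_v$ and $s_u$.

\begin{lemma}\label{links:lemma}
The groups $E_{v,u}$ are infinite, and $b_0^{(2)}(E_v)=b_1^{(2)}(E_v)=0$.
\end{lemma}
\begin{proof}
We may suppose $v=0$. There are $4600$ or $552$ minimal vectors $a$ such that $u-a$ is also minimal, according to the norm of $u$. Since $\psi(u)>0$, at least one of $a$ and $u-a$ lies in $A$. So $E_{0,u}$ has more than $25$ generators and is infinite.

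We use two results of Peterson and Thom \cite{PT}. A group has $b_1^{(2)}=0$ if it is generated by two subgroups with $b_1^{(2)}=0$ that have infinite intersection. It also has $b_1^{(2)}=0$ if it is generated by a subgroup $H$ with $b_1^{(2)}(H)=0$ and by elements that each commute with an infinite subgroup of $H$.

The $4600$ minimal vectors with $a\cdot a_0=2$ have the shapes
$$(4,0,\pm4,0^{21}),\quad(0,4,\pm4,0^{21}),\quad(2,2,\pm2^6,0^{16}),\quad(3,1,\pm1^{22}),\quad(1,3,\pm1^{22}).$$
There are $77$ octads that contain the first two coordinates. Each supports $56$ of these vectors, which are the vertices of a Gosset polytope $3_{21}$. They generate the reflection group of the right-angled polytope $P^7\subset\Hy^7$, see \cite{IMM}, and this lattice has $b_1^{(2)}=0$.

If two of the octads share a third coordinate, their groups share the infinite dihedral group given by a pair $(4,0,\pm4,0^{21})$. Any two of the last $22$ coordinates lie in one of the octads, so the $77$ groups are connected by such intersections. Hence the vectors of the first three shapes generate a group with $b_1^{(2)}=0$.

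Let $y$ have one of the last two shapes, and fix one of the octads. The vector $(2,2,\pm2^6,0^{16})$ on this octad whose signs agree with those of $y$ has product $5/2$ with $y$, so it is not in $\Lambda$. Changing one of its last six signs therefore gives a vector of $\Lambda$, and this has product $2$ with $y$. So $s_y$ commutes with at least $6\cdot77$ of the previous generators, and we may add it.

Finally, a minimal vector with $a\cdot a_0=4$, $1$, or $0$ has product $2$ with respectively $4600$, $275$, or $44$ of the $4600$ vectors above. These numbers exceed $25$, so we may add all the remaining elements of $A$.
\end{proof}

Replacing $\psi$ with $-\psi$ we get groups $E_v^-$ and $E_{v,u}^-$ with the same properties.

\begin{lemma}\label{generic:lemma}
There is a rational class $\eta$ on a torsion-free finite-index subgroup $G'<\Gamma$ with the following properties. It is non-zero on the intersection of $G'$ with every conjugate of $E_{v,u}$ and $E^-_{v,u}$. On the intersection of $G'$ with every conjugate of $E_v$ and $E_v^-$, both $\eta$ and $-\eta$ lie in $\Sigma^1$.
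\end{lemma}
\begin{proof}
Let $G<\Gamma$ be the fundamental group of a finite cover with a special wall system. The intersections of $G$ with the conjugates in the statement fall into finitely many $G$-conjugacy classes of subgroups $H$. Induce to $G$ the chain complex of a finite classifying space of each $H$. By Lemma \ref{links:lemma} and (\ref{approx:eqn}), we can apply Corollary \ref{kielak:cor} over $\Q$ to all these complexes, in degrees up to $0$ or $1$ respectively. We get $G'$ and $\eta$.

Over $G'$, each induced complex splits as a sum of complexes induced from the groups $H'=G'\cap gHg^{-1}$. The Novikov ring of $H'$ is a direct summand of that of $G'$ as a $\Q H'$-module. So the Novikov homology of every $H'$ vanishes in the same degrees, which is what we need.
\end{proof}

\subsection{The height function}
Let $\Sigma$ be the Cayley $2$-complex of $W$. Its vertex set is $W$. It has an edge \emph{labelled} $v$ for each coset of $\langle s_v\rangle$, and a square or a hexagon for each coset of each finite group $\langle s_u,s_v\rangle$. It is simply connected, but not locally finite.

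We build a complex $X$ by replacing each vertex $w$ with a copy $\{w\}\times\R^{24}$ of Euclidean space. The edge labelled $v$ now joins $(w,v)$ to $(ws_v,v)$. A $2$-cell with labels $u,v$ is attached along its edges and along the straight segments $[u,v]$ between them. The complex $X$ is simply connected, and $\Gamma$ acts on it properly and cocompactly.

The stabiliser in $G'$ of each Euclidean space acts on it by translations. So there is a function $f\colon W\times\R^{24}\to\R$ that is $\eta$-equivariant and affine on each Euclidean space. For a large integer $T$, the function
$$F(w,x)=T\psi(x)+f(w,x)$$
is equivariant for the class $\varphi=T\psi+\eta$, and non-constant on each Euclidean space.

The \emph{height} $h(e)$ of an edge is the smaller of the values of $F$ at its ends. The height of a $2$-cell is the least height of its edges. Let $\Sigma_t\subset\Sigma$ consist of all the vertices, and of the edges and $2$-cells of height at least $t$.

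In $X$, consider the union of the half-spaces $\{F\geq t\}$ and of these edges and $2$-cells. It is homotopy equivalent to $\Sigma_t$, and it agrees with a superlevel set of $\varphi$ up to a bounded shift of $t$. By the definition of $\Sigma^2$, the next proposition gives $\varphi\in\Sigma^2$. The same argument with $-\psi$ and $-\eta$ gives $-\varphi\in\Sigma^2$.

\begin{prop}\label{push:prop}
If $T$ is large, there is a constant $c$ such that every $\Sigma_t$ is connected and every loop in $\Sigma_t$ is null-homotopic in $\Sigma_{t-c}$.
\end{prop}
\begin{proof}
In this proof \emph{bounded} means bounded independently of $T$ and of the cells considered. The group $G'$ has finitely many orbits of cells in $X$, so $f$ varies by a bounded amount along bounded paths. This gives the following remark.

\begin{itemize}
\item[($*$)] Let $e$ be an edge labelled $v$. Let a path of bounded length start at an end of $e$, with labels at bounded distance from $v$. If an edge of the path has a label $u$ with $\psi(u)>\psi(v)$, its height is at least $h(e)+T-O(1)$.
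\end{itemize}

Let $e$ be an edge from $w$ to $ws_v$, and let $p$ be a word in the generators of $E_v$. The word $ps_vp^{-1}$ defines a path with the same ends as $e$. It is homotopic to $e$ through a strip of squares. We write $ep$ for its middle edge.

By Lemma \ref{generic:lemma}, the function $p\mapsto h(ep)$ is unbounded above on $E_v$. Moreover there is a bounded $c_0$ such that any $p,p'\in E_v$ are joined, in the Cayley graph of $E_v$, by a path along which this function is at least $\min\{h(ep),h(ep')\}-c_0$. We call $ps_vp^{-1}$ a \emph{detour} of $e$ if $p$ has bounded length and $h(ep)\geq h(e)+c_0+1$.

We claim that, for large $T$, two detours of $e$ are homotopic in $\Sigma_{h(e)+1}$. Join $p$ to $p'$ by a path as above, which we may take of bounded length. Along it there is a strip of squares from $ep$ to $ep'$. The edges labelled $v$ in this strip have height at least $h(e)+1$, and so do the others by ($*$). What remains are two loops of bounded length in the cosets $wE_v$ and $ws_vE_v$. They bound discs of bounded size in these cosets, and the discs lie in $\Sigma_{h(e)+1}$ by ($*$). This proves the claim.

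We define a map $\Phi\colon\Sigma\to\Sigma$ that fixes the vertices and sends each edge to one of its detours. By ($*$) we have $\Phi(e)\subset\Sigma_{h(e)+1}$. Moreover $e$ is homotopic to $\Phi(e)$ in $\Sigma_{h(e)-c}$ for a bounded $c$.

Let $\sigma$ be a $2$-cell with labels $v,u$, where $\psi(u)>\psi(v)$. We show that $\Phi(\partial\sigma)$ is null-homotopic in $\Sigma_{h(\sigma)+1}$. The edges labelled $v$ of a $2$-cell have heights at bounded distance from each other. By Lemma \ref{generic:lemma}, there is therefore a word $q$ of bounded length in the generators of $E_{v,u}$, such that $qs_vq^{-1}$ is a detour for each of these edges of $\sigma$.

If $e\subset\partial\sigma$ is labelled $v$, the claim homotopes $\Phi(e)$ to $qs_vq^{-1}$. If $e$ is labelled $u$, we homotope $\Phi(e)$ to $e$ and then to $qs_uq^{-1}$, through two strips of bounded size. All the labels in these strips have $\psi>\psi(v)$, so the strips lie in $\Sigma_{h(\sigma)+1}$ by ($*$). After cancelling the backtracks $q^{-1}q$ we are left with the boundary of the parallel $2$-cell $\sigma q$. Its height is at least $h(\sigma)+1$, by the choice of $q$ and by ($*$).

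So $\Phi$ extends over the $2$-cells with $\Phi(\Sigma_t)\subset\Sigma_{t+1}$. High powers of $\Phi$ move any path into $\Sigma_t$ and fix its ends, so $\Sigma_t$ is connected. A loop $\gamma$ in $\Sigma_t$ is homotopic to $\Phi^i(\gamma)$ in $\Sigma_{t-c}$ for every $i$. It bounds a disc in $\Sigma$, and for large $i$ the image of this disc under $\Phi^i$ lies in $\Sigma_t$.
\end{proof}

This concludes the proof of Theorem \ref{leech:teo}.

\end{document}
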